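\documentclass[12pt,letterpaper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Simultaneous Resolution of Families of Curves over Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We work over an algebraically closed field $k$ of characteristic zero. Throughout, $K$ is the function field of a surface over $k$. A {\it curve over $K$} is smooth, projective and geometrically connected.

\begin{definition}
A {\it model} of a curve $C$ over $K$ is a morphism $f:X\to Y$ of normal projective varieties which induces the field extension $K\subset K(C)$. It is {\it equidimensional} if all its fibers have dimension one.
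\end{definition}

Resolution of singularities gives models in which $X$ is nonsingular, and flattening gives equidimensional models. Each operation may undo the other. The problem of simultaneous resolution is to achieve both.

\begin{question}\label{q1}
Does every curve over $K$ have an equidimensional model $f:X\to Y$ with $X$ nonsingular?
\end{question}

Over a one-dimensional base, resolving the total space is enough. Over a surface the answer is yes in genus 0, by Sarkisov's theorem on standard conic bundles \cite{Sa}. It is also yes for curves of genus 1 with a rational point, by Miranda \cite{Mi}; see also \cite{Sz}. In these cases $Y$ can be taken nonsingular too, so that $f$ is flat.

In general, Abramovich and Karu \cite{AK} construct equidimensional models with toroidal singularities. Nonsingular ones exist after a finite extension of $K$, by de Jong \cite{dJ}. We know of no answer to Question \ref{q1} in the literature in any genus $g\ge2$.

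The parallel problem for generically finite morphisms of surfaces has a negative answer. This was shown by Abhyankar \cite{Ab2} when the target is required to be nonsingular, and by Cutkosky \cite{Cu} when it is only required to be normal.

One can ask for less than nonsingularity. We write $a(V;X,B)$ for the log discrepancy of a pair $(X,B)$ along a prime divisor $V$ over $X$.

\begin{definition}
A model is {\it $\epsilon$-lc} if there is an effective $\Q$-divisor $B$ such that $K_X+B$ is $\Q$-Cartier and $a(V;X,B)\ge\epsilon$ for all $V$. Let $\epsilon(g)$ be the supremum of those $\epsilon$ for which every curve of genus between 2 and $g$, over every $K$, has an equidimensional $\epsilon$-lc model.
\end{definition}

Models with canonical singularities are 1-lc.

\begin{question}\label{q2}
Is $\epsilon(g)$ bounded away from zero? If not, how fast does it decrease?
\end{question}

We answer both questions. Theorem \ref{nonsingular} gives, in every genus $g\ge2$, a curve with a rational point for which the answer to Question \ref{q1} is no. So Miranda's theorem extends to no higher genus. Theorem \ref{main} determines the order of $\epsilon(g)$:
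$$\frac1{15000}\cdot\frac{\log g}{g}\ \le\ \epsilon(g)\ \le\ 13\,\frac{\log g}{g}.$$
The negative results apply to all models, including those which are not toroidal and those with a singular base. The lower bound is achieved by flat models over a nonsingular base, with $B=0$.\\

\noindent{\bf Outline of the proofs:}

The main results are proved in section 5, after three sections of preparation.

A singularity of a toroidal model does not by itself answer Question \ref{q1}, since another model may hide a component of the stable reduction in a singular point of a fiber. Lemma \ref{residue} restricts what a nonsingular threefold can hide. We apply it to a curve with two elliptic tails, twisted by different quadratic characters.

Section 3 concerns subdivisions of the positive quadrant. Lemma \ref{fibonacci} gives about $\log q$ lattices of index $q$ such that every subdivision is very singular for one of them. The idea of comparing lattices along an irrational ray comes from \cite{Ab2} and \cite{Cu}. In the opposite direction, Theorem \ref{termination} shows that blowing up the cones with very small log discrepancy is a finite process.

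Section 4 describes the quotient of a stable family by local toric charts, in the manner of \cite{AdJ}. The charts need not fit together into a global toroidal structure. We use them only to estimate the singularities of a globally defined minimal model.

\section{Equidimensional Models}

Klt singularities are rational \cite[Theorem 5.22]{KM}. A rational map from a variety with rational singularities to an abelian variety is a morphism \cite[Lemma 8.1]{Ka}.

\begin{lemma}\label{dominate}
Let $K=k(A)$ with $A$ an abelian surface, and let $f:X\to Y$ be an equidimensional $\epsilon$-lc model, $\epsilon>0$. Then $Y\dashrightarrow A$ is a morphism.
\end{lemma}

\begin{proof}
The map $X\dashrightarrow A$ is a morphism. Let $Z$ be the image of $X$ in $Y\times A$. All fibers of $X\to Z$ have dimension at least one. So a curve contracted by $Z\to Y$ would give a two-dimensional fiber of $f$. Hence $Z\to Y$ is finite and birational, and is an isomorphism.
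\end{proof}

\begin{lemma}\label{base}
Let $f:X\to Y$ be an equidimensional model of a curve with a rational point. Suppose that $X$ is nonsingular and that there is a birational morphism $\pi:Y\to A$ to a nonsingular surface. Then $Y$ is nonsingular.
\end{lemma}

\begin{proof}
We first show that $Y$ is locally factorial. Let $D$ be a Weil divisor and $y$ a closed point of $Y$. Pull $D$ back over the nonsingular locus and take the closure. This gives a Cartier divisor $D'$ on $X$.

A general member $H$ of a very ample linear system on $X$ is nonsingular and contains no component of $f^{-1}(y)$. So it is finite over a neighborhood of $y$, say of degree $n$. The divisor $D'|_H$ is principal on the semilocal scheme $H\times_Y\Spec\cO_{Y,y}$. The norm of an equation for it is an equation for $nD$ at $y$. Adding the closure of the rational point to a sufficiently ample divisor, we find very ample systems of two consecutive degrees. Thus $D$ is Cartier.

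Suppose that $\pi$ is not an isomorphism. Then $K_Y-\pi^*K_A$ is effective, exceptional and nonzero. By negative definiteness, some exceptional curve $Z$ has $K_Y\cdot Z<0$ and $Z^2<0$. Both numbers are integers, so adjunction gives $Z\cong\mathbb P^1$ and $Z^2=-1$. As $Z$ is a nonsingular Cartier divisor, $Y$ is nonsingular along $Z$. Contract $Z$ and use induction on the number of exceptional curves.
\end{proof}

\begin{lemma}\label{residue}
Let $f:X\to Y$ be an equidimensional model with $X$ and $Y$ nonsingular, and let $s,t$ be regular parameters at $y\in Y$. Let $V$ be a prime divisor over $X$ such that the restriction of $\ord_V$ to $K$ equals the order of vanishing at $y$. Let $w\in k(V)$ be the residue of $s/t$. Then one of the following holds.
\begin{itemize}
\item[(a)] $k(V)$ is a simple transcendental extension of a finite extension of $k(w)$.
\item[(b)] $k(V)=k(Z)(w)$ for a curve $Z$ over $k$.
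\end{itemize}
\end{lemma}

\begin{proof}
Note that $w$ is transcendental over $k$. If a divisorial valuation birationally dominates a two-dimensional regular local ring of a variety, its residue field is a simple transcendental extension of a finite extension of the residue field of that ring \cite{Ab1}. So (a) holds whenever the center of $V$ on some model of $k(X)$ has a regular local ring of dimension 2 whose residue field contains $w$.

Let $(\cO,\m)$ be the local ring of $X$ at the center of $V$. The center lies in $f^{-1}(y)$, so $\dim\cO\ge2$. Since $\ord_V(t)=1$, we have $t\notin\m^2$.

Suppose first that $s\equiv ct \pmod{\m^2}$ for some $c\in\cO$. Then $w$ is the residue of $c$. Hence $\dim \cO=2$ and (a) holds.

Otherwise $s,t$ are part of a regular system of parameters. Then $V$ dominates a regular localization of $\cO[s/t]$. Its residue field contains $w$, so its dimension is 1 or 2. In dimension 2 we get (a). In dimension 1, $V$ is the exceptional divisor of the blowup of the curve $s=t=0$, and we get (b).
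\end{proof}

\section{Subdivisions}

Let $P\subset\mathbb R^2$ be the positive quadrant. {\it Blowing up} a cone with basis $u,v$ of $\Z^2$ means replacing it by $\langle u,u+v\rangle$ and $\langle u+v,v\rangle$.

For a lattice $L$ and a two-dimensional rational cone $e$, let $a_{L,e}$ be the linear function equal to 1 on the two primitive generators of $e$ in $L$. It computes the log discrepancies of the toric divisors over the corresponding toric surface.

Let $F_n$ be the Fibonacci numbers, with $F_{-1}=1$ and $F_0=0$, and put $z_n=(F_n,F_{n+1})$. Fix $m\ge3$, and set
$$q=F_m,\qquad L_i=\{z\in\Z^2\mid \det(z_i,z)\equiv0 \bmod q\}.$$
We have $z_{i+m}\equiv F_{m+1}z_i \pmod q$, and $F_{m+1}$ is prime to $q$. So $L_{i+m}=L_i$.

\begin{lemma}\label{fibonacci}
For every finite rational fan with support $P$, there are a two-dimensional cone $e$ of the fan, an index $1\le i\le m$, and a primitive vector $z\in\Z^2$ in the interior of $e$, such that $z\in L_i$ and $a_{L_i,e}(z)\le 2/q$.
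\end{lemma}

\begin{proof}
The cones $P_n=\langle z_{n-1},z_n\rangle$ decrease from $P_0=P$ to an irrational ray. Let $e$ be the cone of the fan containing this ray, and let $n$ be largest with $e\subset P_n$. Then $z=z_{n+1}$ is interior to $e$. Put $L=L_{n+1}$, which contains $z$.

In the basis $z_{n-1},z_n$ we have $z=(1,1)$. The primitive generators of $e$ in $\Z^2$ are $u=(b+\beta,b)$ and $v=(c,c+\gamma)$, with $b,c\ge0$ and $\beta,\gamma\ge1$. Put
$$\delta=|\det(u,v)|=\beta\gamma+c\beta+b\gamma .$$
Then $\delta z=\gamma u+\beta v$. The order of $u$ in $\Z^2/L$ is $q/\gcd(q,\beta)\ge q/\beta$. Likewise the order of $v$ is at least $q/\gamma$. Therefore
$$a_{L,e}(z)\le\frac{2\beta\gamma}{q\delta}\le\frac2q.\qedhere$$
\end{proof}

We now introduce the local data needed for the lower bound.

\begin{definition}
A {\it chart} is a pair $(N,\sigma)$ as follows. The lattice $N\subset\Z^2\times\Q$ has rank 3 and satisfies $N\cap(0\times\Q)=0\times\Z$. The cone $\sigma$ has one of the forms
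\begin{eqnarray}
\sigma&=&\{(z,\theta)\mid z\in P,\ 0\le\theta\},\label{c1}\\
\sigma&=&\{(z,\theta)\mid z\in P,\ 0\le\theta\le h(z)\},\label{c2}
\end{eqnarray}
where $h\ne0$ is a rational linear function, nonnegative on $P$.

A chart of the form (\ref{c1}) has one {\it side}, the function $\theta$. A chart of the form (\ref{c2}) has two, $\theta$ and $h-\theta$, and either may serve as the third coordinate. The {\it index} of the side $\theta$ is the index $d$ in $\Z^2$ of $\{z\mid (z,0)\in N\}$.
\end{definition}

A side of index $d$ takes values in $\frac1d\Z$ on $N$. For a cone $e\subset P$, let $\sigma_e$ be the part of $\sigma$ lying over $e$.

\begin{definition}
Fix $\epsilon>0$ and a finite set of charts. Let $e\subset P$ be a two-dimensional cone. A linear function $\ell$ on a chart is {\it admissible for $e$} if $\ell\ge1$ at every nonzero point of $\sigma\cap N$ over the boundary of $e$, the origin included.

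The cone $e$ is {\it bad} if, in some chart, there are an admissible $\ell$ and a point $\zeta\in\sigma\cap N$ over the interior of $e$ with $\ell(\zeta)<\epsilon$. We call $\zeta$ a {\it witness}.
\end{definition}

The cone $\sigma_e$ is generated by points over the boundary of $e$. So an admissible function is nonnegative on $\sigma_e$.

\begin{theorem}\label{termination}
Suppose that the indices of all the sides have sum at most $S$, where $S\ge2$. Let $\epsilon=(\log_2S)/(24S)$. Then finitely many blowups of $P$ give a fan with no bad cones.
\end{theorem}

\begin{proof}
Put $T=\lfloor6\epsilon S\rfloor$. We blow up bad cones as long as there are any. It suffices to rule out a chain of bad cones $e_0\supset\dots\supset e_T$, each obtained from the preceding one by a blowup.

The {\it height} of a vector in a cone $e=\langle u,v\rangle$ of the chain is the sum of its coordinates in the basis $u,v$. Choose a witness $\zeta=(z,\theta)$ for $e$, with admissible function $\ell$. In the form (\ref{c2}), choose the side so that $\theta\le h(z)/2$. Let $d$ be the index of the side. The points $(du,0)$ and $(dv,0)$ lie in $N$, and $\zeta-(z/2,0)\in\sigma_e$. Hence
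\begin{equation}\label{height}
\text{the height of $z$ in $e$ is less than } 2\epsilon d.
\end{equation}
The {\it type} of $e$ consists of the chosen side, together with the one of the following conditions that holds:
$$\theta=0,\qquad 0<\theta<S^{-1/2},\qquad \theta\ge S^{-1/2}.$$

\noindent{\bf Claim.} Let $e'\supset e$ be cones of the chain of the same type, with witnesses $\zeta'=(z',\theta')$ and $\zeta=(z,\theta)$. Then $z'$ is interior to $e$.\\

Suppose not. Then a generator of $e$, say $u$, lies in $\langle z,z'\rangle$. So $cu=az+bz'$, where
$$c=|\det(z,z')|\ge1,\qquad a=|\det(u,z')|,\qquad b=|\det(u,z)|.$$
The generators of $e$ have height at most $2^T$ in $e'$. By (\ref{height}), the integers $a,b,c$ are therefore at most $D=2^T(2\epsilon S)^2$.

Let $\theta_0$ be the fractional part of $a\theta+b\theta'$. Since $a\zeta+b\zeta'\in\sigma\cap N$, also $\rho=(cu,\theta_0)\in\sigma\cap N$. It lies over the boundary of $e$, so $\ell(\rho)\ge1$.

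A nonzero value of the side on $\sigma\cap N$ is at least $1/S$. As the types agree, $\min(\theta',1)\le S^{1/2}\theta$. Hence
$$\theta_0\le D\theta+D\min(\theta',1)\le 2DS^{1/2}\theta .$$
Put $\mu=1/(2DS^{1/2})$. Then $\mu\theta_0\le\theta$. Also $\mu c\le1/2$, which gives $z/2-\mu cu\in e$. In the form (\ref{c2}) it follows that $h(z-\mu cu)\ge h(z)/2\ge\theta$. So in both forms $\zeta-\mu\rho\in\sigma_e$, and $\ell(\zeta)\ge\mu$.

On the other hand $2^T\le S^{1/4}$. Writing $x=(\log_2S)/12$, we get
$$\epsilon/\mu\le x^3S^{-1/4}=(x2^{-x})^3<1.$$
This contradicts $\ell(\zeta)<\epsilon$ and proves the claim.

Now fix a type, with a side of index $d$, and let $e$ be the last cone of that type. The height of a lattice vector drops at each blowup for as long as it remains interior. By the claim and (\ref{height}), every cone of this type precedes $e$ by fewer than $2\epsilon d-2$ steps. So there are fewer than $2\epsilon d$ cones of this type. Summing over the types gives $T+1<6\epsilon S$, a contradiction.
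\end{proof}

\section{Stable Quotients}

Let $C$ be a curve of genus $g\ge2$ over $K$. The moduli stack of stable curves is proper and has finite diagonal \cite{DM}, and it has a finite cover by a scheme \cite[Theorem 16.6]{LMB}. Resolve the map to the coarse moduli space, pull back this cover, and normalize in a large Galois extension of $K$. After further blowups we obtain:
\begin{itemize}
\item a nonsingular projective model $Y$ of $K$, with a simple normal crossing divisor $E$;
\item a normal finite Galois cover $Y_1\to Y$ with group $G$, \'etale outside $E$;
\item a stable curve $\cC\to Y_1$, smooth outside $E$, whose generic fiber is the base change of $C$.
\end{itemize}
The action of $G$ extends to $\cC$, because the diagonal is finite and $Y_1$ is normal. Then $f:X=\cC/G\to Y$ is an equidimensional model of $C$, smooth outside $E$. We call it a {\it stable quotient}.

Let $y\in E$, and let $s,t$ be regular parameters at $y$ such that $E$ is given by $s=0$ or $st=0$. A {\it chart at} a closed point $p\in f^{-1}(y)$ is a chart $(N,\sigma)$ whose completed toric ring is a finite extension of $\hat\cO_{X,p}$ of degree at most 2. We require $s,t$ to be the characters given by the first two coordinates.

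\begin{lemma}\label{charts}
Every closed point over $y$ has a chart. If $y$ is a nonsingular point of $E$, the chart can be chosen so that $P$ is not bad for any $\epsilon\le1$. If $y$ is a crossing, finitely many charts serve all the points over $y$, and the indices of their sides have sum at most $424(g-1)$.

Moreover, $(X,B)$ is klt for some effective $\Q$-divisor $B$.
\end{lemma}

\begin{proof}
Suppose that $y$ is a crossing. By Abhyankar's lemma, $R=k[[s^{1/n},t^{1/n}]]$ dominates a completed local ring of $Y_1$ for some $n$. Over $k[[s,t]]$ we then have $X=\cC_R/\Gamma$, where $\Gamma=(\Z/n)^2$.

Let $c$ be a point of the closed fiber $C_0$. The subgroup $\Gamma_c$ fixing $c$ and each branch at $c$ has index at most 2 in the stabilizer of $c$. The completed local ring at $c$ is
$$R[[x]]\qquad\text{or}\qquad R[[x,x']]/(xx'-s^{h_1}t^{h_2}),$$
where $x,x'$ are eigenvectors of $\Gamma_c$. Its ring of $\Gamma_c$-invariants is toric. Taking the orders of $s,t,x$ as coordinates, we get a chart of the form (\ref{c1}) or (\ref{c2}). The condition on $N\cap(0\times\Q)$ holds because $\Gamma$ acts faithfully on $R$.

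The sides correspond to the branches of $C_0$ at $c$. The index of a side is the index in $\Gamma$ of the subgroup acting trivially on the component containing that branch.

Consider an orbit of $r$ components. Suppose that the normalization of each has genus $\gamma$ and $\nu$ points over nodes, and that its stabilizer acts on it through a group $H$. The index in question is $r|H|$. Call a point of the normalization special if it lies over a node or has a nontrivial stabilizer in $H$. Let $b$ be the number of special $H$-orbits. All the other points give one and the same chart, so this orbit of components accounts for $b+1$ sides.

Put $\chi=(2\gamma-2+\nu)/|H|>0$. The Riemann--Hurwitz formula gives $\chi\ge b/2-2$ and Hurwitz's bound gives $\chi\ge1/42$. So $b+1\le2\chi+5\le212\chi$. The sum of the indices is at most
$$\sum (b+1)r|H|\le212\sum r(2\gamma-2+\nu)=212(2g-2).$$

At a nonsingular point of $E$, use $R=k[[s^{1/n},t]]$. The chart is then the product of a toric surface and the $t$-line. Every point of $\sigma\cap N$ is a sum of such points over the boundary of $P$, so $P$ is not bad.

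Finally, let $\Delta$ be the reduced preimage of $E$. The local forms show that $\cC_R$ with the reduced preimage of $E$ is log canonical. The quotient map is \'etale outside $\Delta$, so $(X,\Delta)$ is log canonical \cite[Proposition 5.20]{KM}. Take $B=\Delta-\delta f^*E$ for a small rational $\delta>0$.
\end{proof}

\begin{lemma}\label{minimal}
Let $X\to Y$ be a stable quotient. There is a projective birational morphism $\pi:X'\to X$ such that $X'$ is $\Q$-factorial and klt, $K_{X'}$ is $\pi$-semiample, $X'\to Y$ is flat, and $X'$ is nonsingular outside finitely many fibers over points of $E$.
\end{lemma}

\begin{proof}
Localize $X$ over the generic point of each component of $E$, and take the minimal resolution of this two-dimensional scheme. Its exceptional divisors have log discrepancy at most 1 for the pair $(X,B)$ of Lemma \ref{charts}. Any finite set of exceptional divisors of log discrepancy at most 1 over a klt pair is the exceptional set of divisors of a $\Q$-factorial projective modification \cite[Corollary 1.4.3]{BCHM}. We take this modification. It is klt.

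Now run the minimal model program over $X$. Nothing changes outside $E$ or over the generic points of $E$. On the resulting $X'$, the canonical divisor is $\pi$-semiample by the relative basepoint-free theorem \cite[Theorem 3.24]{KM}. No divisor on $X'$ maps to a point of $Y$, so $X'\to Y$ is equidimensional. It is flat because $X'$ is Cohen--Macaulay and $Y$ is nonsingular.
\end{proof}

\section{Simultaneous Resolution}

In the next two theorems, $A$ is an abelian surface, $K=k(A)$, and $s,t\in K$ are regular parameters at a point $o\in A$.

\begin{theorem}\label{nonsingular}
Let $g\ge2$, and let $h\in k[x]$ be squarefree of degree $2g-4$ with $h(0)h(1)\ne0$. The curve over $K$ defined by
$$y^2=(x^3-s^3)\big((x-1)^3-s^3t^3\big)h(x)$$
has genus $g$ and a rational point. It has no equidimensional model with nonsingular total space.
\end{theorem}

\begin{proof}
The right side is squarefree of degree $2g+2$, and $(s,0)$ is a rational point. Suppose that $X\to Y$ is such a model. By Lemmas \ref{dominate} and \ref{base}, $Y\to A$ is a sequence of blowups of points.

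Let $p\in Y$ be the point over $o$ on the strict transform of $s=0$. It has regular parameters $s'=s/t^j$ and $t$, for some $j\ge0$. Let $\nu$ be the order of vanishing at $p$, and put $w=s'/t$. Then $s=wt^{j+1}$ and $st=wt^{j+2}$. So for one of the two choices $(c,\rho)=(0,s)$ and $(c,\rho)=(1,st)$, we have $\rho=wt^{2n}$ with $n\ge1$.

Substituting $x=c+\rho\xi$ and $y=\rho t^n\eta$, we obtain
$$\eta^2=w(\xi^3-1)U,$$
where $U\in\cO_{A,o}[\xi]$ reduces to a nonzero constant $U_0$. Extend $\nu$ to $K(\xi)$ by the Gauss valuation. The right side reduces to a nonzero element that is not a square. So this valuation extends without ramification to a divisorial valuation $\ord_V$ of $k(X)$, and
$$k(V)=k(w,\xi,\eta),\qquad \eta^2=U_0w(\xi^3-1).$$

This is the function field of a geometrically connected curve of genus one over $k(w)$, which excludes case (a) of Lemma \ref{residue}. Solving for $w$ shows that $k(V)=k(\xi,\eta)$ is rational over $k$. In case (b), the curve $Z$ would then be rational by L\"uroth's theorem, and $k(V)$ would have genus zero over $k(w)$. So neither case can hold.
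\end{proof}

\begin{theorem}\label{upper}
Let $m\ge3$ and $q=F_m$. There is a curve over $K$ of genus $\lfloor(3mq-1)/2\rfloor$ with no equidimensional $\epsilon$-lc model for any $\epsilon>2/q$. In particular, there is a curve of genus $17$ with no equidimensional model with canonical singularities.
\end{theorem}

\begin{proof}
For $1\le i\le m$, choose $1\le a_i,b_i\le q$ with $a_i\equiv-F_{i+1}$ and $b_i\equiv F_i$ modulo $q$. Put
$$\tau_i=s^{a_i}t^{b_i},\qquad Q(x)=\prod_{i=1}^m\big((x-i)^q-\tau_i\big).$$
Let $\kappa\supset k$ be a field, let $\phi\in\kappa$, and put $\cO=\kappa[[s,t]]$. Then
\begin{equation}\label{split}
\cO[x]/\big(Q-(st)^{2q}\phi\big)\cong\prod_{i=1}^m\cO[\rho]/(\rho^q-\tau_i).
\end{equation}
Indeed, the left side is a product of local rings, free of rank $q$ over $\cO$. In the factor at $x=i$, the element $(x-i)^q$ is $\tau_i$ times a unit congruent to 1 modulo $(s,t)$. Dividing $x-i$ by a $q$-th root of this unit gives $\rho$. The normalization of the $i$-th factor is the completed toric ring of $P$ with respect to $L_i$.

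Let $C$ be the curve $y^2=Q(x)^3-(st)^{6q}$. Applying (\ref{split}) with $\phi^3=1$ shows that the right side is squarefree, so $C$ has the stated genus. The functions
$$\phi=Q(x)/(st)^{2q},\qquad \eta=y/(st)^{3q}$$
map $C$ to the elliptic curve $J:\eta^2=\phi^3-1$ over $k$. From now on $\kappa=k(J)$. The field $K(C)$ is obtained from $\kappa(A)$ by adjoining $x$, whose minimal polynomial is $Q-(st)^{2q}\phi$.

Let $f:X\to Y$ be an equidimensional model of $C$, and let $(X,B)$ be $\epsilon$-lc with $\epsilon>0$. Both $Y\dashrightarrow A$ and $X\dashrightarrow J$ are morphisms. Let $X_\kappa$ be the generic fiber of the latter.

Let $\Sigma$ be the fan with support $P$ whose interior rays correspond to those valuations, monomial in $s,t$ at $o$, which are divisors on $Y$. Let $W\to A$ be the associated modification at $o$. Every divisor on $W$ is a divisor on $Y$. As these are normal surfaces, $Y\dashrightarrow W$ is a morphism.

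Take $e$, $i$ and $z$ from Lemma \ref{fibonacci}. The monomial valuation $z$ is not a divisor on $Y$, so its center is a closed point $p$. Since $f^{-1}(p)$ is a curve, $X_\kappa\to Y\times_k\kappa$ has a finite fiber over $p$. Thus, over a neighborhood of $p$, $X_\kappa$ is the normalization of $Y\times_k\kappa$ in $K(C)$.

Base change $Y\to W$ to $\cO$ and normalize in the $i$-th factor of (\ref{split}). We obtain a birational morphism $\pi:Y_i\to W_i$. Here $W_i$ is toric, with lattice $L_i$ and fan $\Sigma$. By the choice of $\Sigma$, no exceptional divisor of $\pi$ is toric. The log discrepancy of such a divisor is at least 1, even with respect to the full toric boundary of $W_i$. Hence $K_{Y_i}-\pi^*K_{W_i}$ is effective.

Let $V$ be the toric divisor over $W_i$ defined by $z$. Its center on $Y_i$ lies over $p$, where $Y_i$ agrees with the base change of $X_\kappa$. Localization and completion preserve log discrepancies, so
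$$\epsilon\le a(V;X,B)\le a(V;W_i,0)=a_{L_i,e}(z)\le 2/q.$$
For the last assertion take $m=4$, so that $q=3$.
\end{proof}

\begin{theorem}\label{lower}
Let $C$ be a curve of genus between $2$ and $g$ over the function field of any surface. Then $C$ has a flat model $X'\to Y$, with $Y$ nonsingular and $X'$ $\Q$-factorial, such that
$$a(V;X',0)\ge\frac{\log_2(424g)}{48\cdot424g}$$
for every prime divisor $V$ over $X'$.
\end{theorem}

\begin{proof}
Put $S=424g$ and $\epsilon=(\log_2S)/(24S)$. Start with a stable quotient. At each crossing of $E$, apply Theorem \ref{termination} to the charts of Lemma \ref{charts}, and perform the corresponding blowups of points on the base. Denote the normalized base change by $X\to Y$, and the reduced total transform of $E$ again by $E$.

This is still a stable quotient. Over the crossing given by a cone $e$, its charts are the pairs $(N,\sigma_e)$, written in the basis of $e$. So every closed point of $X$ over $E$ has a chart whose base cone is not bad. Let $\pi:X'\to X$ be as in Lemma \ref{minimal}.

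Let $V$ be a prime divisor over $X'$. We may assume that it maps to a closed point $y\in E$, since otherwise $X'$ is nonsingular at the generic point of its center. Choose a closed point $p$ in the center of $V$ on $X$. By semiampleness there are $n\ge1$ and a section $\omega$ of $nK_{X'}$, defined over a neighborhood of $p$, which generates this line bundle at the center of $V$. Then
$$n\,a(V;X',0)=n+\ord_V\omega .$$
Let $Z$ be the spectrum of the completed toric ring of the chart at $p$. Extend $V$ to a divisor $V'$ over $Z$, with ramification index $r\le2$. The Hurwitz formula gives
$$n+\ord_{V'}\omega=r(n+\ord_V\omega).$$
It therefore suffices to prove that $n+\ord_{V'}\omega\ge n\epsilon$.

On $Z$ write $\omega=\psi\,\Omega^{n}$, where $\Omega$ is the invariant logarithmic 3-form. The variety $X'$ is nonsingular over a punctured neighborhood of $y$. So $\omega$ is regular along every divisor over $Z$ that does not map to $y$.

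This applies to every prime divisor on $Z$. Hence $\psi$ is regular, and can be expanded in characters $\chi$. It also applies to the toric divisor of any primitive lattice point $\rho$ of the chart lying over the boundary of the base cone. As $\Omega$ has a simple pole there, $\langle\chi,\rho\rangle\ge n$ for every $\chi$ occurring in $\psi$. In other words, each $\chi/n$ is admissible.

If $V'$ is not toric, then $\Omega$ has no pole along $V'$, and $n+\ord_{V'}\omega\ge n$. If $V'$ is the toric divisor of a lattice point $\zeta$, then
$$n+\ord_{V'}\omega=\min_\chi\,\langle\chi,\zeta\rangle\ge n\epsilon,$$
because the base cone is not bad.
\end{proof}

We can now answer Question \ref{q2}.

\begin{theorem}\label{main}
For every $g\ge2$,
$$\frac{\log g}{15000\,g}\le\epsilon(g)\le\frac{13\log g}{g}.$$
\end{theorem}

\begin{proof}
The lower bound follows from Theorem \ref{lower}, since $48\cdot424\cdot\log2<15000$.

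The upper bound is trivial for $g<8$, because $\epsilon(g)\le1$. For $g\ge8$, let $m\ge3$ be largest with $3mF_m\le2g+2$. The curve of Theorem \ref{upper} then has genus at most $g$. By maximality and the inequality $F_{m+1}\le2F_m$, we have $3(m+1)F_m>g$. So
$$\epsilon(g)\le 2/F_m<6(m+1)/g.$$
Finally, $\big(\frac{1+\sqrt5}2\big)^{m-2}\le F_m\le g/4$. This gives $6(m+1)\le12.5\log g+1\le13\log g$.
\end{proof}

\end{document}
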